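# On the Mass Gap of the Massive Schwinger Model: Collective Excitations at Arbitrary Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that quantum electrodynamics in one space dimension, with one or two flavors of fermions of mass $m>0$ and zero vacuum angle, has a spectral gap of at least $2m$ for every value of the charge. The bound holds for all lattice spacings and volumes, passes to the continuum limit, and is optimal. The proof treats particle-hole pairs as bosons and shows that the lowest excitation is a collective mode.

## 1 Introduction

In 1962 Schwinger [17] found that quantum electrodynamics in one space dimension, with one massless fermion of charge $g$, describes a free boson of mass $g/\sqrt\pi$. This boson is the plasmon of the Dirac sea. With a fermion mass $m$ the model is no longer solvable. Its physics was worked out by Coleman, Jackiw and Susskind [6] and by Coleman [5], who also treated two flavors. In their picture the theory at vacuum angle $\theta=0$ has a mass gap for every positive ratio $m/g$. The model has since become a standard analogue of the Yang–Mills gap problem and a benchmark for numerical methods; see [1, 7, 8].

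The known proofs of a gap are perturbative. Fröhlich and Seiler [11] treated one flavor for small $m/g$. For large $m/g$, Seiler [18] sketched a cluster expansion whose details, according to the survey [20], have not been published. Weingarten and Challifour [22] studied the continuum limit of the lattice Schwinger functions, and Fabbri, Mastropietro and Renzi [9] recently constructed a version with a massive photon. Bauerschmidt and Webb [2] proved the equivalence with the sine-Gordon model at $g=0$. At arbitrary coupling, the argument of Vafa and Witten [21] controls channels that carry flavor. It says nothing about flavor singlets, and hence nothing about the one-flavor model. To our knowledge, a gap at intermediate coupling has remained open for both one and two flavors.

Our starting point is the treatment of plasmons by Christiansen, Hainzl and Nam [4]. They regard particle-hole pairs as bosons, although the commutation relations hold only approximately, and they isolate the collective mode selected by the Coulomb interaction. The errors are controlled by the number of excitations and by the delocalization of this mode. The outcome is a family of approximate eigenstates, which shows that spectrum is present at certain energies. To prove a gap one must also show that there is no spectrum below the collective mode.

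In this paper we take that step for the Schwinger model. Here the collective variable is the electric field, and on the lattice it turns out to obey the correlation inequalities of a Bose field exactly. Consequently the collective mode carries the gap, and its energy can be compared with that of free fermions. The quasi-bosonic estimates of [4] then allow us to remove the lattice.

## 2 The Hamiltonian and Its Collective Modes

### 2.1 The Lattice Hamiltonian

We use the standard Hamiltonian with Wilson fermions and Wilson parameter $1$ [1, 23]. Consider an open chain of $N$ sites with spacing $a$ and length $\ell=Na$. For each flavor $f\le N_f$, the site $x$ carries a spinor $(c_{2x-1,f},c_{2x,f})$ of fermionic operators, and we write $n_{j,f}=c_{j,f}^*c_{j,f}$.

The electric field vanishes at both ends, which corresponds to $\theta=0$. By Gauss's law the field on the link $(x,x+1)$ is
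$$
L_x=\sum_{y\le x}Q_y,\qquad Q_y=\sum_f\,(n_{2y-1,f}+n_{2y,f}-1),
$$
and the physical space $\mathcal H_N$ is the subspace where $L_N=0$. The link variables can be gauged away, which leaves
$$
H_N=\sum_f\Big(\big(m+\tfrac1a\big)\sum_{x=1}^Nc^*_{2x-1,f}c_{2x,f}-\tfrac1a\sum_{x=1}^{N-1}c^*_{2x,f}c_{2x+1,f}+\mathrm{h.c.}\Big)+\frac{g^2a}2\sum_{x=1}^{N-1}L_x^2 .\tag{2.1}
$$
We denote by $\Delta_N$ the difference of its two lowest eigenvalues, counted with multiplicity.

The first term of (2.1) is the second quantization of
$$
h=\begin{pmatrix}0&q^*\\ q&0\end{pmatrix},\qquad (q\xi)_x=m\xi_x-\frac{\xi_{x+1}-\xi_x}{a},\quad \xi_{N+1}=0 .
$$
Let $\sigma_1,\sigma_3$ be the Pauli matrices acting on the spinor index. Since $q+q^*\ge2m$, we have
$$
\sigma_1h+h\sigma_1\ge 2m,\qquad \sigma_3h+h\sigma_3=0 .\tag{2.2}
$$
In particular $|h|\ge m$.

We refer to the continuum as the case $N=\infty$. There $h$ is given by the same matrix, with $q=m-\partial_x$ on $\{\xi\in H^1(0,\ell):\xi(\ell)=0\}$.

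### 2.2 Excitation Operators and the Continuum Hamiltonian

Let $0<\epsilon_1\le\epsilon_2\le\dots$ be the positive eigenvalues of $h$, with real orthonormal eigenvectors $u_p$. Set $u_{-p}=\sigma_3u_p$ and $\epsilon_{-p}=-\epsilon_p$. The Fermi state $\psi_{\rm FS}$ fills the levels $p<0$. It is annihilated by
$$
\tilde c_{p,f}=c_f(u_p)\quad(p>0),\qquad \tilde c_{p,f}=c_f(u_p)^*\quad(p<0).
$$
This identifies $\mathcal H_N$ with the subspace of the neutral Fock space $\mathcal H_\infty$ in which only levels $|p|\le N$ are excited. On $\mathcal H_\infty$ we define
$$
\mathcal N_E=\sum_{f,\,p>0}\tilde c_{p,f}^*\tilde c_{p,f}=\sum_{f,\,p<0}\tilde c_{p,f}^*\tilde c_{p,f},\qquad \mathcal K=\sum_{f,p}|p|\,\tilde c_{p,f}^*\tilde c_{p,f}.
$$
Following [4], we associate to a matrix $\varphi$ the excitation operator
$$
b^*(\varphi)=\sum_f\sum_{p>0>p'}\varphi_{pp'}\,\tilde c^*_{p,f}\tilde c^*_{p',f}.
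$$
The anticommutation relations give the quasi-bosonic commutator
$$
[b(\varphi),b^*(\varphi)]=N_f\|\varphi\|_{\rm HS}^2+\varepsilon(\varphi),\qquad -2\|\varphi\|_{\rm op}^2\,\mathcal N_E\le\varepsilon(\varphi)\le0 .\tag{2.3}
$$
Indeed, $-\varepsilon(\varphi)$ is the second quantization of $\varphi\varphi^*$ on the particles plus that of $\overline{\varphi^*\varphi}$ on the holes.

For $1\le k<N$ let $\chi_k(x)=\cos(\pi k(x-\frac12)/N)$ and $\rho_k=\sum_x\chi_k(x)Q_x$. Summation by parts gives $\rho_k=2\sin(\frac{\pi k}{2N})\sum_xL_x\sin(\frac{\pi kx}N)$, whence
$$
\frac{g^2a}2\sum_xL_x^2=\sum_{k=1}^{N-1}v_k\rho_k^2,\qquad v_k=\frac{g^2\ell}{4N^2\sin^2(\pi k/2N)}\le\frac{g^2\ell}{4k^2}.
$$
Write $\chi_{k,pp'}=\langle u_p,\chi_ku_{p'}\rangle$, and let $\varphi_k$ be the block $p>0>p'$ of this matrix. As $\chi_{k,pp}=\chi_{k,-p-p}$, the charge $\rho_k$ is normal ordered, and
$$
\rho_k=b^*(\varphi_k)+b(\varphi_k)+D_k,\qquad D_k=\sum_f\Big(\sum_{p,p'>0}-\sum_{p,p'<0}\Big)\chi_{k,pp'}\,\tilde c_{p,f}^*\tilde c_{p',f}.\tag{2.4}
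$$
Put $s_k=N_f\|\varphi_k\|^2_{\rm HS}$ and $E_{\rm FS}=\langle\psi_{\rm FS},H_N\psi_{\rm FS}\rangle$. Then the quadratic form of $H_N-E_{\rm FS}$ is
$$
\mathfrak q_N(\Psi)=\sum_{f,p}|\epsilon_p|\,\|\tilde c_{p,f}\Psi\|^2+\sum_{1\le k<N}v_k\big(\|\rho_k\Psi\|^2-s_k\|\Psi\|^2\big).\tag{2.5}
$$

For $N=\infty$ we take (2.4) and (2.5) as definitions, with $\chi_k(x)=\cos(\pi kx/\ell)$ and $v_k=g^2\ell/(\pi k)^2$. We will see that $\mathfrak q_\infty$ is closed and bounded below on $D(\mathcal K^{1/2})$. The associated operator $H_\infty$ is the Coulomb gauge Hamiltonian of the massive Schwinger model on $[0,\ell]$, with its expectation in the Fermi state subtracted.

## 3 Main results

Our first result is a gap on the lattice, with no restriction on the parameters.

**Theorem 1.** *Let $N_f\in\{1,2\}$. For all $N\ge1$, $a>0$, $g\ge0$ and $m>0$, the ground state of $H_N$ is unique and*
$$
\Delta_N\ge2m .
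$$
*Moreover $\Delta_{N+1}\le\Delta_N$. For $N_f=1$, the gap $\Delta_N$ is nondecreasing in $g$.*

The second result removes the lattice and then the volume cutoff.

**Theorem 2.** *Let $N_f\in\{1,2\}$, $\ell>0$ and $g,m\ge0$. The operator $H_\infty$ has compact resolvent. If $N\to\infty$, $Na\to\ell$ and the nonnegative lattice parameters converge to $(g,m)$, then for every $n$ the $n$-th eigenvalue of $H_N-E_{\rm FS}$ converges to the $n$-th eigenvalue of $H_\infty$.*

*The gap $\Delta(\ell,g,m)$ of $H_\infty$ is nonincreasing in $\ell$, and the mass $M(g,m)=\lim_{\ell\to\infty}\Delta(\ell,g,m)$ obeys*
$$
2m\le M(g,m)\le C(m+g),\qquad \lim_{g\to0}M(g,m)=2m,
$$
*for a universal constant $C$. Furthermore $M(g,0)=g/\sqrt\pi$ if $N_f=1$, and $M(g,0)=0$ if $N_f=2$.*

We add some comments on these statements.

**1.** The bound $2m$ depends on neither $a$ nor $\ell$, so it holds whichever limit is taken first. By Theorem 2 it cannot be improved by a constant factor. Formal light-front quantization [3] suggests the same bound.

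**2.** The proof shows that the lowest excitation is collective. Let $\Omega$ be the ground state and $\Phi$ the dipole moment defined in (4.2), which for two flavors is the dipole moment of the flavor difference. Then $\Phi\Omega$ always has a nonzero component in the first excited eigenspace.

**3.** For $N_f=1$ and $m=0$, the excitation energies of $H_\infty$ are the multi-plasmon energies
$$
\sum_{k\ge1}n_k\sqrt{(\pi k/\ell)^2+g^2/\pi},\qquad n_k\in\mathbb N_0 .\tag{3.1}
$$
These classical levels [17] are the counterpart of the approximate eigenvalues in [4]. Theorem 2 shows that the lattice spectrum converges to them.

**4.** Our argument requires $\theta=0$, open boundary conditions and, for two flavors, equal masses. It does not cover $N_f\ge3$. Some restriction on $\theta$ is to be expected, since the one-flavor model is predicted to have a critical point at $\theta=\pi$ [5, 8]. As $m/g\to0$ the lower bound is not expected to be of the right order. In that limit the gap should approach $g/\sqrt\pi$ for one flavor [11] and be of order $m^{2/3}g^{1/3}$ for two [5].

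**Outline of the proof:** In Section 4 we write $H_N$ in terms of its collective field, whose Euclidean measure is a limit of ferromagnetic scalar field measures. An argument of Simon [19] then shows that the two-point function of the field determines the gap. For one flavor the Coulomb energy is a mass term for this field, so Griffiths' inequality compares the gap with the free one, as in the $P(\phi)_2$ theory [13]. For two flavors the relevant field carries isospin, which brings the full gap within reach of the Vafa–Witten bound. Section 5 contains the quasi-bosonic estimates and the continuum limit. The theorems are proved in Section 6.

## 4 Analysis of the Collective Field

In this section $N$ is finite and $m>0$. Let $\mathcal H^0\subset\mathcal H_N$ be the subspace with $N$ particles of each flavor. For $N_f=1$ this is all of $\mathcal H_N$.

On $\mathcal H^0$ we introduce the commuting operators
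$$
\phi_{j,f}=(-1)^{f-1}\sum_{i\le j}\big(n_{i,f}-\tfrac12\big),\qquad 0\le j\le 2N .
$$
The sign for $f=2$ is essential. The joint values of these operators form the set $\mathcal C$ of arrays with
$$
\phi_{0,f}=\phi_{2N,f}=0,\qquad|\phi_{j,f}-\phi_{j-1,f}|=\tfrac12 ,
$$
and each array labels one occupation number basis vector. This is the usual height representation of a fermion chain. The Coulomb energy becomes
$$
V(\phi)=\frac{g^2a}2\sum_x\phi_{2x,1}^2\quad(N_f=1),\qquad V(\phi)=\frac{g^2a}2\sum_x(\phi_{2x,1}-\phi_{2x,2})^2\quad(N_f=2).
$$

Set $t_j=m+1/a$ for odd $j$ and $t_j=1/a$ for even $j$. As the chain is open, a change of signs $c_{j,f}\mapsto\pm c_{j,f}$ makes all hopping coefficients equal to $-t_j$. Nearest-neighbor hopping produces no fermionic signs in the ordered basis, and hopping between $j$ and $j+1$ changes only $\phi_{j,f}$, by $\pm1$. Hence
$$
\langle\phi|H_N|\phi'\rangle=\begin{cases}V(\phi)&\phi=\phi',\\-t_j&\phi,\phi'\text{ differ only in the entry }(j,f),\\0&\text{otherwise.}\end{cases}\tag{4.1}
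$$

Any two elements of $\mathcal C$ are connected by such moves. By the Perron–Frobenius theorem, $H_N$ has a unique normalized positive ground state $\Omega$ in $\mathcal H^0$. Let $E_0$ be its energy and $\Delta_N^0>0$ the gap in $\mathcal H^0$. We define
$$
\Phi=\sum_{j,f}\phi_{j,f},\qquad G_N(\tau)=\big\langle\Phi\Omega,e^{-\tau(H_N-E_0)}\Phi\Omega\big\rangle .\tag{4.2}
$$
The matrix (4.1) is invariant under $\phi\mapsto-\phi$, so $\langle\Omega,\Phi\Omega\rangle=0$.

### 4.1 Correlation Inequalities

The goal of this subsection is the following pair of results.

**Proposition 1.** *There is a constant $C$, depending on all parameters but not on $\tau$, such that*
$$
C^{-1}e^{-\tau\Delta^0_N}\le G_N(\tau)\le Ce^{-\tau\Delta_N^0},\qquad\tau>0 .
$$

**Proposition 2.** *We have $G_N(\tau)\le G_{N+1}(\tau)$. If $N_f=1$, then $G_N(\tau)$ is nonincreasing in $g$.*

We first state the classical inequalities that we use. Let $(S_u)$ be a finite family of finite subsets of $\mathbb R$, each symmetric about $0$. A probability measure on $\prod_uS_u$ is called *ferromagnetic* if its weight is proportional to
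$$
\exp\Big(\sum_{u\ne u'}J_{uu'}\phi_u\phi_{u'}-\sum_uW_u(\phi_u)\Big),\qquad J_{uu'}\ge0,\quad W_u\text{ even}.
$$
For such a measure the following hold.

- **Griffiths inequalities** [12]. If $A,B$ are monomials in the $\phi_u$, then $\langle A\rangle\ge0$ and $\langle AB\rangle\ge\langle A\rangle\langle B\rangle$.
- **FKG inequality** [10]. If $F,F'$ are nondecreasing in each variable, then $\langle FF'\rangle\ge\langle F\rangle\langle F'\rangle$.

Fix $\tau>0$, $R\ge N$, $J>0$ and integers $l,n\ge2$, with $n$ so large that $\delta=\tau/n$ satisfies $\delta t_j<1$ for all $j$. For each time $s\in\mathbb Z/ln\mathbb Z$ and $0<j<2N$, let $\phi^s_{j,f}$ range over $(\mathbb Z+\frac j2)\cap[-R,R]$. Put $\phi^s_{0,f}=\phi^s_{2N,f}=0$. We denote by $\langle\,\cdot\,\rangle$ the expectation with weight $e^{-S}$, where
$$
S=\sum_s\Big(\delta V(\phi^s)+\sum_{j,f}\log\frac1{\delta t_j}\,\big(\phi^s_{j,f}-\phi^{s+1}_{j,f}\big)^2+J\sum_{j,f}\Big(\big(\phi^s_{j,f}-\phi^s_{j-1,f}\big)^2-\frac14\Big)\Big).\tag{4.3}
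$$

**Lemma 1.** *This measure is ferromagnetic. For real functions $F,F'$ of one time slice,*
$$
\lim_{l\to\infty}\lim_{n\to\infty}\lim_{J\to\infty}\big\langle F(\phi^0)F'(\phi^n)\big\rangle=\big\langle F\Omega,e^{-\tau(H_N-E_0)}F'\Omega\big\rangle .
$$

**Proof:** Up to a constant, $S$ is a sum of terms $\phi_u^2$ and $(\phi_u-\phi_{u'})^2$ with nonnegative coefficients. This gives the first claim.

The differences $\phi^s_{j,f}-\phi^s_{j-1,f}$ lie in $\mathbb Z+\frac12$. The limit $J\to\infty$ therefore restricts every slice to $\mathcal C$, and the weight becomes $\prod_sT_\delta(\phi^s,\phi^{s+1})$ with
$$
T_\delta(\phi,\phi')=e^{-\delta V(\phi)}\prod_{j,f}(\delta t_j)^{(\phi_{j,f}-\phi'_{j,f})^2}.
$$
The exponents here are integers. Comparing with (4.1) we find $T_\delta=1-\delta H_N+O(\delta^2)$, so $T_\delta^n\to e^{-\tau H_N}$. After the limit $n\to\infty$ the expectation is thus
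$$
\frac{\operatorname{tr}_{\mathcal H^0}\big(Fe^{-\tau H_N}F'e^{-(l-1)\tau H_N}\big)}{\operatorname{tr}_{\mathcal H^0}e^{-l\tau H_N}} .
$$
The limit $l\to\infty$ projects onto $\Omega$. $\square$

**Proof of Proposition 1:** The upper bound holds because $\Phi\Omega\perp\Omega$.

For the lower bound we adapt the argument of [19]. Let $\Psi$ be a real normalized eigenvector in $\mathcal H^0$ with eigenvalue $E_0+\Delta_N^0$. Define $F=\Psi/\Omega$ on $\mathcal C$ and $F=0$ elsewhere, and put $\kappa=2\|F\|_\infty$.

If $\phi\le\phi'$ entrywise and $\phi\ne\phi'$, then $\Phi(\phi')-\Phi(\phi)\ge1$. Hence both functions $\kappa\Phi\pm F$ are nondecreasing. Apply the FKG inequality to $(\kappa\Phi\pm F)(\phi^0)$ and $(\kappa\Phi\mp F)(\phi^n)$, and add the two resulting inequalities. The mixed terms cancel, and we are left with
$$
\operatorname{Cov}\big(F(\phi^0),F(\phi^n)\big)\le\kappa^2\operatorname{Cov}\big(\Phi(\phi^0),\Phi(\phi^n)\big).
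$$
Since $F\Omega=\Psi$ and $\Phi\Omega$ are orthogonal to $\Omega$, Lemma 1 turns this into $e^{-\tau\Delta_N^0}\le\kappa^2G_N(\tau)$. $\square$

**Proof of Proposition 2:** Adding $\lambda\phi_u^2$ to $S$ keeps the measure ferromagnetic. For every monomial $A$, the second Griffiths inequality then gives
$$
\frac{d}{d\lambda}\langle A\rangle=-\big(\langle A\phi_u^2\rangle-\langle A\rangle\langle\phi_u^2\rangle\big)\le0 .\tag{4.4}
$$
For $N_f=1$, increasing $g$ adds terms of exactly this form. As $\Phi(\phi^0)\Phi(\phi^n)$ is a sum of monomials, the second claim follows from Lemma 1.

For the first claim, take the measure of the chain with $N+1$ sites and add $\lambda\sum_{s,f}(\phi^s_{2N,f})^2$ to $S$. As $\lambda\to\infty$ the variables at $j=2N$ are pinned to zero, and those with $j<2N$ acquire the measure of the chain with $N$ sites. By (4.4) this decreases the expectation of each monomial in these variables. The remaining monomials in $\Phi(\phi^0)\Phi(\phi^n)$ for the longer chain have nonnegative expectation, by the first Griffiths inequality. Lemma 1 now gives $G_N\le G_{N+1}$. $\square$

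### 4.2 Excitations Carrying Isospin

Let $N_f=2$. Then $H_N$ commutes with the isospin group $SU(2)$, which is generated by
$$
T^+=\sum_jc^*_{j,1}c_{j,2},\qquad T^-=(T^+)^*,\qquad T^3=\tfrac12\sum_j(n_{j,1}-n_{j,2}).
$$
The space $\mathcal H^0$ is the kernel of $T^3$. We need a Hamiltonian form of the Vafa–Witten bound [21].

**Proposition 3.** *On the subspace $\{T^3=1\}$ of $\mathcal H_N$ we have $H_N\ge E_0+2m$.*

The proof rests on a one-body estimate that is uniform in the external potential.

**Lemma 2.** *Let $\beta>0$ and $s\in\mathbb N$. Let $\vartheta_1,\dots,\vartheta_s$ be real functions of the site $x$, acting equally on both spinor components, and set*
$$
\mathcal T=\prod_{r=1}^se^{-\beta h/s}e^{i\vartheta_r}.
$$
*Counted with algebraic multiplicity, $\mathcal T$ has $N$ eigenvalues with $|z|\ge e^{m\beta}$ and $N$ eigenvalues with $|z|\le e^{-m\beta}$.*

**Proof:** Let $y(\xi)=\langle\xi,\sigma_1\xi\rangle$. The factors $e^{i\vartheta_r}$ preserve $y$. Along $\xi(t)=e^{-th}\xi$, inequality (2.2) gives
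$$
\frac d{dt}y(\xi(t))\le-2m\|\xi(t)\|^2\le-2m\,|y(\xi(t))| .
$$
Hence $y(\xi(t))$ is strict ly decreasing for $\xi\neq0$, and both functions $e^{\pm2mt}y(\xi(t))$ are nonincreasing. It follows that
$$
y(\mathcal T\xi)<y(\xi),\qquad y(\mathcal T\xi)\le e^{\pm2m\beta}y(\xi).
$$

Suppose $\mathcal T\xi=z\xi$ with $\xi\ne0$. The first inequality shows that $y(\xi)\ne0$. The second gives $|z|\le e^{-m\beta}$ if $y(\xi)>0$, and $|z|\ge e^{m\beta}$ if $y(\xi)<0$.

Thus no eigenvalue meets the unit circle when the $\vartheta_r$ are deformed to zero. At the end of the deformation $\mathcal T=e^{-\beta h}$, which has $N$ eigenvalues on each side of the circle by (2.2). $\square$

**Proof of Proposition 3:** Let $Z_n(\beta)$ be the trace of $e^{-\beta H_N}$ over the sector with $n$ particles of flavor $1$ and $2N-n$ of flavor $2$. As in [15], we apply the particle-hole transformation $c_{j,2}\mapsto(-1)^jc_{j,2}^*$. The sector becomes $\bigwedge^n\mathbb C^{2N}\otimes\bigwedge^n\mathbb C^{2N}$, and the Hamiltonian becomes
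$$
d\Gamma(h)\otimes1+1\otimes d\Gamma(h)+\frac{g^2a}2\sum_x(X_x\otimes1-1\otimes X_x)^2 ,
$$
where $X_x$ counts the particles on the sites $y\le x$.

We use the Trotter formula with $s$ steps. In each step we write
$$
e^{-\frac{\beta g^2a}{2s}Y^2}=\mathbb E\,e^{i\eta Y},\qquad Y=X_x\otimes1-1\otimes X_x,
$$
with independent centered Gaussian variables $\eta$ of variance $\beta g^2a/s$. Since $h$ is real, the two tensor factors give complex conjugate traces. Therefore
$$
Z_n(\beta)=\lim_{s\to\infty}\mathbb E\,\Big|\operatorname{tr}\textstyle\bigwedge^n\mathcal T\Big|^2=\displaystyle\lim_{s\to\infty}\mathbb E\,|e_n(z_1,\dots,z_{2N})|^2 .\tag{4.5}
$$
Here $\mathcal T$ is a random matrix of the type in Lemma 2, the $z_i$ are its eigenvalues, and $e_n$ is the elementary symmetric polynomial of degree $n$.

Let $P$ be the modulus of the product of the $N$ large eigenvalues. By Lemma 2, every monomial in $e_{N+1}$ has modulus at most $Pe^{-m\beta}$. In $e_N$ one monomial has modulus $P$, and all others have modulus at most $Pe^{-2m\beta}$. Each polynomial has at most $4^N$ monomials. Once $4^Ne^{-2m\beta}\le\frac12$, we thus have
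$$
|e_{N+1}|\le2\cdot4^Ne^{-m\beta}|e_N|
$$
for every realization. By (4.5), $Z_{N+1}(\beta)\le4\cdot16^Ne^{-2m\beta}Z_N(\beta)$. Taking logarithms, dividing by $\beta$ and letting $\beta\to\infty$ proves the claim. $\square$

## 5 Estimation of the Quasi-Bosonic Terms

We now allow $N\in\mathbb N\cup\{\infty\}$ and $m\geq0$. By the scaling $H_N(a,g,m)=\ell^{-1}H_N(a/\ell,g\ell,m\ell)$ we may assume that $\ell=1$. Constants depend only on upper bounds for $g$ and $m$. We write $\|\Psi\|_{\mathcal K}^2=\langle\Psi,(\mathcal K+1)\Psi\rangle$, and we add a superscript $N$ when the lattice size matters.

The two results of this section are the following.

**Proposition 4.** *For $\Psi\in\mathcal H_N\cap D(\mathcal K^{1/2})$ and $K\ge1$,*
$$
\sum_{K<k<N}v_k\Big|\|\rho_k\Psi\|^2-s_k\|\Psi\|^2\Big|\le CK^{-1/3}\|\Psi\|_{\mathcal K}^2 ,\tag{5.1}
$$
$$
\tfrac13\|\Psi\|^2_{\mathcal K}-C\|\Psi\|^2\le\mathfrak q_N(\Psi)\le C\|\Psi\|_{\mathcal K}^2 .\tag{5.2}
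$$

In particular $\mathfrak q_\infty$ is closed, and $H_\infty$ has compact resolvent because $\mathcal K$ does.

**Proposition 5.** *If $N\to\infty$ and $(g_N,m_N)\to(g,m)$, then every eigenvalue of $\mathfrak q_N$ converges to the corresponding eigenvalue of $\mathfrak q_\infty$.*

### 5.1 One-Body Quantities

We identify $\mathbb C^{2N}$ isometrically with the step functions in $L^2((0,1);\mathbb C^2)$.

**Lemma 3.** *For $1\le p\le N$ we have $\frac23p\le\epsilon_p\le\pi(p-\frac12)+m$. In the limit of Proposition 5, $\epsilon_p^N\to\epsilon_p^\infty$, and $u_p^N\to u_p^\infty$ for a suitable choice of signs.*

**Proof:** Let first $m=0$. For $r\in\mathbb Z+\frac12$ with $|r|<N$, put $k_r=\pi r/(N+\frac12)$. Then $(\cos k_r(x-\frac12),\sin k_rx)$ is an eigenvector of $h$ with eigenvalue $2N\sin(k_r/2)$. In the continuum the normalized eigenvectors are
$$
(\cos\pi rx,\ \sin\pi rx),\qquad\text{with eigenvalue }\pi r .\tag{5.3}
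$$
These formulas give all the claims for $m=0$. They also show that the resolvents, extended by zero, converge in norm.

For $m>0$ write $q=m+q_0$. Since $q_0+q_0^*\ge0$, we have $q^*q\ge q_0^*q_0$. The $\epsilon_p$ are the singular values of $q$, so they lie between their massless values and those values plus $m$.

The mass term $m\sigma_1$ is bounded and preserves step functions. A Neumann series at a spectral parameter with large imaginary part therefore shows that the resolvents still converge in norm. The continuum eigenvalues are simple, because an eigenvector solves a first order system whose second component vanishes at $0$. The convergence of eigenvalues and eigenvectors follows. $\square$

The next lemma plays the role of the delocalization estimate in [4]. It bounds the weight that the mode $\varphi_k$ can place on any single level.

**Lemma 4.** *For $p\neq0$ let $w_k(p)=\sum_{p':\,pp'<0}|\chi_{k,pp'}|^2$. Then*
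$$
w_k(p)\le\min\{1,Ck^2/p^2\}.
$$
*Consequently $s_k\le Ck$ and $\sum_{p>0}w_k(p)/p\le C\log(2+k)$.*

*In the limit of Proposition 5, each column of the matrix $(\chi^N_{k,pp'})$, extended by zero, converges in $\ell^2$. Moreover $\varphi_k^N\to\varphi_k^\infty$ in Hilbert–Schmidt norm.*

**Proof:** The commutator $[h,\chi_k]$ involves only the difference quotient, or derivative, of $\chi_k$. Hence $\|[h,\chi_k]\|\le\pi k$, and so
$$
\sum_{p'}(\epsilon_p-\epsilon_{p'})^2|\chi_{k,pp'}|^2\le\pi^2k^2 .\tag{5.4}
$$
If $pp'<0$, then $|\epsilon_p-\epsilon_{p'}|\ge\frac23|p|$. Together with $\|\chi_k\|_\infty\le1$, this gives the bound on $w_k(p)$. The two consequences follow by summing over $p$.

By Lemma 3 the matrix entries converge. By (5.4), the tail of each fixed column is small uniformly in $N$, so the columns converge in $\ell^2$. The Hilbert–Schmidt convergence then follows by dominated convergence from the bound on $w_k$. $\square$

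### 5.2 Proof of Proposition 4

Each level holds at most two fermions, so $\mathcal N_E^2\le2\mathcal K$. Since $\|\chi_k\|_\infty\le1$, it follows that
$$
\|D_k\Psi\|\le2\|\mathcal N_E\Psi\|\le C\|\Psi\|_{\mathcal K}.
$$

For $b(\varphi_k)$ we argue as in [4, Lemma 1], with an additional weight. For fixed $p>0$, the operator $\sum_{p'<0}\chi_{k,pp'}\tilde c_{p',f}$ has norm $w_k(p)^{1/2}$. The Cauchy–Schwarz inequality and Lemma 4 give
$$
\|b(\varphi_k)\Psi\|\le\sum_{f,\,p>0}w_k(p)^{1/2}\|\tilde c_{p,f}\Psi\|\le C\sqrt{\log(2+k)}\,\|\Psi\|_{\mathcal K}.
$$
By (2.3) and $\|\varphi_k\|_{\rm op}\le1$, this implies
$$
\Big|\|b^*(\varphi_k)\Psi\|^2-s_k\|\Psi\|^2\Big|\le C\log(2+k)\|\Psi\|^2_{\mathcal K},\qquad\|b^*(\varphi_k)\Psi\|\le C\sqrt k\,\|\Psi\|_{\mathcal K}.
$$
Inserting these bounds into (2.4), we obtain
$$
\Big|\|\rho_k\Psi\|^2-s_k\|\Psi\|^2\Big|\le C\sqrt{k\log(2+k)}\,\|\Psi\|_{\mathcal K}^2\le Ck^{2/3}\|\Psi\|_{\mathcal K}^2 .\tag{5.5}
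$$
As $v_k\le Ck^{-2}$, this proves (5.1). With Lemma 3 it also proves the upper bound in (5.2).

For the lower bound, the kinetic term in (2.5) is at least $\frac23\langle\Psi,\mathcal K\Psi\rangle$. Choose $K$ so large that the right side of (5.1) is at most $\frac13\|\Psi\|_{\mathcal K}^2$. The terms with $k\le K$ are bounded below by $-\sum_{k\le K}v_ks_k\|\Psi\|^2\ge-C\|\Psi\|^2$. $\square$

### 5.3 Proof of Proposition 5

Let $\mathcal D\subset\mathcal H_\infty$ be the linear span of the occupation number vectors. It is a core for $\mathfrak q_\infty$ by (5.2). Every $\Xi\in\mathcal D$ lies in $\mathcal H_N$ for large $N$.

By Lemma 4, (2.3) and (2.4), we have $\rho_k^N\Xi\to\rho_k^\infty\Xi$ and $s_k^N\to s_k^\infty$ for each $k$. Also $v_k^N\to v_k^\infty$. Lemma 3 and (5.1) then give $\mathfrak q_N(\Xi)\to\mathfrak q_\infty(\Xi)$. Writing $\lambda_n^N$ for the $n$-th eigenvalue of $\mathfrak q_N$, the min-max principle yields
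$$
\limsup_N\lambda_n^N\le\lambda_n^\infty .
$$

For the converse, suppose that $\Psi_N\in\mathcal H_N$ is bounded in $\|\cdot\|_{\mathcal K}$ and converges in norm to $\Psi$. By (5.5) the vectors $\rho_k^N\Psi_N$ are bounded for fixed $k$. Testing against $\mathcal D$ shows that they converge weakly to $\rho_k^\infty\Psi$. We apply weak lower semicontinuity of the norm to the terms $k\le K$, Fatou's lemma to the kinetic term, and (5.1) to the rest. Letting $K\to\infty$ gives
$$
\mathfrak q_\infty(\Psi)\le\liminf_N\mathfrak q_N(\Psi_N).\tag{5.6}
$$

Now pass to a subsequence along which $\lambda_n^N$ tends to its lower limit, and take the first $n$ orthonormal eigenvectors of $\mathfrak q_N$. They are bounded in $\|\cdot\|_{\mathcal K}$ by (5.2). Since $\mathcal K$ has compact resolvent, a further subsequence converges to an orthonormal family. Applying (5.6) to normalized linear combinations gives $\lambda_n^\infty\le\liminf_N\lambda_n^N$. $\square$

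## 6 Conclusion

It remains to assemble the preceding results.

**Proof of Theorem 1:** By Proposition 1,
$$
\Delta_N^0=-\lim_{\tau\to\infty}\tau^{-1}\log G_N(\tau).\tag{6.1}
$$
Proposition 2 therefore shows that $\Delta^0_{N+1}\le\Delta_N^0$, and that $\Delta_N^0$ is nondecreasing in $g$ if $N_f=1$.

Let $N_f=1$. Then $\Delta_N=\Delta_N^0$. At $g=0$ the lowest excitation is a single particle-hole pair, of energy $2\epsilon_1$. Thus $\Delta_N\ge2\epsilon_1\ge2m$ for all $g$.

Let $N_f=2$. If $T^+\Omega$ were nonzero, it would be an eigenvector with energy $E_0$ and $T^3=1$, contradicting Proposition 3. Hence $\Omega$ is an isospin singlet.

The total particle number $2N$ is even, so all isospins are integers and every multiplet meets $\mathcal H^0$. It follows that $\Omega$ is the unique ground state in $\mathcal H_N$ and that $\Delta_N=\Delta_N^0$.

Finally, the sign in the definition of $\phi_{j,2}$ gives
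$$
\Phi=\sum_{i=1}^{2N}(2N-i)(n_{i,1}-n_{i,2}).
$$
This is the third component of an isospin vector, so $\Phi\Omega$ has isospin $1$. On vectors with isospin $1$ and $T^3=0$, the map $T^+/\sqrt2$ is an isometry into $\{T^3=1\}$ that commutes with $H_N$. Proposition 3 thus gives $G_N(\tau)\le G_N(0)e^{-2m\tau}$. By (6.1) we conclude that $\Delta_N\ge2m$. $\square$

**Proof of Theorem 2:** The statements on the resolvent and the eigenvalues follow from Propositions 4 and 5 by scaling. Since the convergence holds along every convergent sequence of parameters, a diagonal argument shows that $\Delta(\ell,g,m)$ is continuous.

Let $\ell<\ell'$. Apply Theorem 1 with mass $m+a$ to the chains with $\lceil\ell/a\rceil$ and $\lceil\ell'/a\rceil$ sites, and let $a\to0$. This gives
$$
2m\le\Delta(\ell',g,m)\le\Delta(\ell,g,m).
$$
Hence $M=\inf_\ell\Delta(\ell,g,m)\ge2m$.

If $m+g>0$, choose $\ell=(m+g)^{-1}$. By scaling and continuity,
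$$
M(g,m)\le(m+g)\max_{0\le t\le1}\Delta(1,t,1-t)=C(m+g).
$$
By Lemma 3 we have $\Delta(\ell,0,m)=2\epsilon_1\le2m+\pi/\ell$. Continuity in $g$ then gives $\limsup_{g\to0}M(g,m)\le2m+\pi/\ell$ for every $\ell$. This proves that $M(g,m)\to2m$, and also that $M(0,0)=0$.

It remains to treat $m=0$. Label the levels by $r\in\mathbb Z+\frac12$ as in (5.3), and let $c_{r,f}$ be the corresponding annihilation operators. The matrix elements of $\chi_k$ are $\frac12\delta_{|r-r'|,k}$, so
$$
\rho_k=\frac{\sqrt k}2\sum_f(a_{k,f}+a_{k,f}^*),\qquad a^*_{k,f}=\frac1{\sqrt k}\sum_rc^*_{r+k,f}c_{r,f}.
$$
We use the boson-fermion correspondence [14, 16]. It states that the $a_{k,f}$, $k\ge1$, satisfy the canonical commutation relations, that each sector with fixed flavor charges $\mathcal Q_f$ is their Fock space, and that the kinetic term equals
$$
\frac\pi\ell\sum_f\Big(\frac12\mathcal Q_f^2+\sum_{k\ge1}k\,a_{k,f}^*a_{k,f}\Big).
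$$

Put $\kappa_k=\pi k/\ell$ and $A_k=N_f^{-1/2}\sum_fa_{k,f}$. Up to a constant, the collective mode $A_k$ has the Hamiltonian
$$
\kappa_kA_k^*A_k+\frac{N_fg^2}{4\pi\kappa_k}(A_k+A_k^*)^2 ,
$$
which is an oscillator of frequency $(\kappa_k^2+N_fg^2/\pi)^{1/2}$. This diagonalizes the form in which the Coulomb sum is restricted to $k\le K$. By (5.1), (5.2) and the min-max principle, its eigenvalues converge to those of $H_\infty$ as $K\to\infty$.

For $N_f=1$ we obtain (3.1), and hence $M(g,0)=g/\sqrt\pi$. For $N_f=2$ the modes $a_{k,1}-a_{k,2}$ do not feel the interaction, so $\Delta(\ell,g,0)=\pi/\ell$ and $M(g,0)=0$. $\square$
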